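\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,22cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{hyp}[theor]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tt}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\en}{\mathfrak e}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Zc}{\mathcal Z}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
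\DeclareMathOperator{\Cov}{Cov}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[The planar XY model with random phase shifts]{Quasi-long-range order for the planar XY model with random phase shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kosterlitz--Thouless phase of the XY model on the square lattice survives weak quenched random phase shifts. For disorder of strength $\sigma$, the averaged two-point function is bounded below by $\frac12|z|^{-C(T+\sigma^2)}$ at all temperatures $e^{-c/\sigma^2}\le T\le c$. This answers a question of Mudry and Wen, and disproves the re-entrant transition at $T\approx\sigma^2$ predicted by Rubinstein, Shraiman, and Nelson. The model is frustrated, so the usual correlation inequalities give no lower bound. We represent the difference of two replicas as a Gaussian field with unbounded random conductances and sparse sources, and close a buckling argument for the currents.

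\medskip\noindent
MSC: 82B44, 82B20, 60K35, 60E15

\noindent
Keywords: XY model, random phase shifts, Kosterlitz--Thouless phase, large-scale regularity, concentration of measure
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

\subsection{Random phase shifts and the Kosterlitz--Thouless phase}

At low temperature, correlations of the planar XY model decay like a power of the distance. This was proved by Fr\"ohlich and Spencer \cite{FS}, and the result has recently been extended to random ferromagnetic couplings \cite{DG,DEG,Pei}. Much less is known when the disorder creates frustration. The basic example is the Hamiltonian
\[
-\sum_{e=(x,x')}\cos(\theta_{x'}-\theta_x-A_e),
\]
where the $A_e$ are independent centered phase shifts of size $\sigma$. It describes magnets with random Dzyaloshinskii--Moriya interactions and Josephson arrays with positional disorder.

\medskip

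The phase diagram of this model has long been debated. Rubinstein, Shraiman, and Nelson \cite{RSN} predicted quasi-long-range order exactly for $\sigma^2<T(1-\frac2\pi T)$, so that order would be lost again on cooling below $T\approx\sigma^2$. Korshunov \cite{Ko} argued that any $\sigma>0$ might destroy order at all temperatures. Later renormalization arguments \cite{NSKL,CF,CLD} and simulations \cite{APV} support an ordered phase without re-entrance. Mudry and Wen \cite{MW}, however, found infinitely many relevant perturbations of the corresponding fixed point, and asked whether the ordered phase exists at all.

On the rigorous side, the inequality of Messager, Miracle-Sol\'e, and Pfister \cite{MMP} shows that phase shifts can only decrease correlations. The closest lower bound that we know of in the literature is due to Garban and Spencer \cite{GS}. It gives long-range order in dimensions three and higher on the Nishimori line $T\approx\sigma^2$, where a gauge identity is available.

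\medskip

We prove here that the planar model has quasi-long-range order whenever $e^{-c/\sigma^2}\le T\le c$, see Theorem~\ref{th:main}. This region extends far to both sides of the Nishimori line, and it excludes both the scenario of \cite{Ko} and the re-entrant line of \cite{RSN}. Lower temperatures, and in particular ground states, are not covered.

\medskip

The main difficulty is that the disorder freezes in a positive density of vortex dipoles, whose interactions are not absolutely summable. We therefore work with the difference of two replicas, in the variables of \cite{Gi,MMP}. By a theorem of Hartman and Watson \cite{HW} (see also \cite{AHPS}), this difference is conditionally Gaussian, with unbounded conductances. We group its defects into neutral clusters by a multiscale procedure in the spirit of \cite{FS,BH}. Each cluster can be swapped between the replicas, as in \cite{Sh}, and so carries a sign. We show that these signs respond only weakly to harmonic fields. For this we decouple them by a Gaussian field as in \cite{BB}, and use the Helffer--Sj\"ostrand formula \cite{HS,NS} and Widman's hole-filling argument \cite{Wi}.

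It remains to show that clusters are rare. Small currents make clusters rare, and rare clusters make free energy differences insensitive to the disorder. By concentration, the currents are then smaller than assumed. Large-scale hole-filling for unbounded coefficients is combined with a logarithmic Sobolev inequality in a buckling argument for homogenization correctors in \cite{CGQ}.

\medskip

We now fix the setting. Let $\Tt=(\Z/L\Z)^2$, with set $E$ of positively oriented edges. A \emph{form} is an element $f$ of $\R^E$, and $|f|$ is its Euclidean norm. It is \emph{closed} if its circulation $\curl f$ around each plaquette vanishes. Distances on the lattice are measured in the maximum norm, and $B(x,r)$ is the corresponding ball. Edges and plaquettes are located at their lower left vertex.

The configuration space is the compact group
\[
\Gc:=\{\vartheta\in(\R/2\pi\Z)^E:\ \curl\vartheta=0\}.
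\]
On $\Z^2$, each $\vartheta\in\Gc$ is the gradient of a spin configuration $\theta$ which is periodic up to a twist. (These are periodic boundary conditions with fluctuating twist.) For $\beta=1/T$ and $A\in\R^E$, let $\langle\cdot\rangle_A$ be the probability measure on $\Gc$ with Haar density
\[
\frac1{\mathsf Z(A)}\exp\Big(\beta\sum_e\cos t_e\Big),\qquad t:=\vartheta-A.
\]
We set $W:=1-\cos$. The symbols $\Pm$, $\E$, and $\Var$ refer to the joint law of disorder and spins. The letters $c,C$ and the sign $\lesssim$ stand for universal constants.

\begin{hyp}\label{hyp}
The $A_e$ are independent and have a common symmetric law, which satisfies the logarithmic Sobolev inequality $\operatorname{Ent}(f^2)\le2\sigma^2\E[(f')^2]$. Moreover, for a sufficiently large universal constant $C_0$,
\[
L\ge C_0,\qquad \beta\ge C_0,\qquad \sigma^2\log\beta\le 1/C_0 .
\]
\end{hyp}

Examples are the Gaussian law of variance $\sigma^2$ and the uniform law on $[-\sigma,\sigma]$. Hypothesis~\ref{hyp} is in force throughout.

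\subsection{Annealed bounds on currents and fluctuations}

Our first result states that the current $\sin t=(\sin t_e)_e$ is sub-Gaussian in every direction, uniformly in the volume.

\begin{theor}[Bound on currents]\label{th:current}
There is a universal $c_0>0$ such that, with $K:=c_0/(T+\sigma^2)$,
\[
\sup_{|\zeta|=1}\E\big[\exp\big(K(\zeta\cdot\sin t)^2\big)\big]\le2 .
\]
Moreover, $\E[W(t_e)]\lesssim T+\sigma^2$.
\end{theor}

This is proved in Section~\ref{sec:current}. The proof also shows that defects are rare, which leads to a variance estimate of spin-wave type. For a Lipschitz function $Y$ on $\Gc$, set
\[
|\partial Y|(\vartheta):=\sup_{w\text{ closed},\,|w|=1}\ \limsup_{r\downarrow0}\frac{|Y(\vartheta+rw)-Y(\vartheta)|}{r}.
\]

\begin{theor}[Annealed Poincar\'e inequality]\label{th:poincare}
Let $\Omega\subset\Tt$ be non-empty. Let $Y:\Gc\to[-1,1]$ be Lipschitz and satisfy $|Y(\vartheta+\nabla f)-Y(\vartheta)|\le|\Omega\cap\supp f|/|\Omega|$ for all $\vartheta$ and all $f:\Tt\to\R$. Then
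\[
\Var[Y]\lesssim(T+\sigma^2)\Big(\E\big[|\partial Y|^2\big]+\frac1{|\Omega|}\Big).
\]
\end{theor}

\subsection{Quasi-long-range order}

Applying Theorem~\ref{th:poincare} scale by scale gives our main result.

\begin{theor}[Power-law decay]\label{th:main}
For all $z\in\Z^2$ with $1\le|z|\le L/4$,
\[
\tfrac12|z|^{-C(T+\sigma^2)}\ \le\ \E\big[\cos(\theta_z-\theta_0)\big]\ \le\ C|z|^{-\frac T{2\pi}}.
\]
For Gaussian phase shifts of variance $\sigma^2$, the upper bound improves to $C|z|^{-\frac{T+\sigma^2}{2\pi}}$.
\end{theor}

The new statement is the lower bound. The upper bounds are classical, and show that its exponent has the optimal order. The bounds and the DLR equations pass to any subsequential limit of the law of $(A,\vartheta)$ as $L\uparrow\infty$. Conditioning on $A$ and taking $\theta_0$ uniform, we obtain a translation-covariant Gibbs state on $\Z^2$ for which the bounds hold for all $z\ne0$. Theorems~\ref{th:poincare} and~\ref{th:main} are proved in Section~\ref{sec:decay}.

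\section{Two replicas and their defects}\label{sec:replicas}

The construction uses a small universal $\e>0$, which is chosen in Section~\ref{sec:peierls}. Constants may depend on $\e$ unless stated otherwise. We choose $\e$ first, then $c_0$, and $C_0$ last. The proofs of Lemmas~\ref{lem:mixture}, \ref{lem:hole}, and~\ref{lem:count} are postponed to the appendix.

\subsection{Gaussian representation}

Fix a deterministic form $\lambda$ with $|\lambda_e|\le\pi$. Given $A$, let $\vartheta$ and $\vartheta'$ be independent, with laws $\langle\cdot\rangle_A$ and $\langle\cdot\rangle_{A+\lambda}$. Set $t':=\vartheta'-A-\lambda$. Define $s\in[-\frac\pi2,\frac\pi2)^E$ by $2s=t+t'$ modulo $2\pi$, and let $y:=t'-s$. Then $t=s-y$, $t'=s+y$, and
\begin{equation}\label{e.trig}
\cos t+\cos t'=2\cos s\cos y,\qquad \sin t'-\sin t=2\cos s\sin y .
\end{equation}
Given $(A,s)$, the variable $y$ lives on the coset $\Gc-(s+A+\lambda)$, with density proportional to $\exp(2\beta\sum_e\cos s_e\cos y_e)$.

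Call a number $a$ \emph{regular} if $1-\e<a\le1+\e$, and \emph{irregular} otherwise. Set $\kappa:=\e^2/4$.

\begin{lem}\label{lem:mixture}
For each $s\in[-\frac\pi2,\frac\pi2]$ there is a law of pairs $(a,\alpha)\in[1-\e,\infty)\times[-\pi,\pi]$ with the following properties. It is invariant under $\alpha\mapsto-\alpha$, and $\alpha=0$ if $a$ is regular. If, given $(a,\alpha)$, the variable $d$ is centered Gaussian with variance $1/(2\beta a)$, then $y:=\alpha+d$ modulo $2\pi$ has density proportional to $e^{2\beta\cos s\cos y}$. Finally, for all $x\in\R$,
\begin{align}
\E\big[\exp\big(2\beta x(ad-\cos s\sin y)-\beta(a+1)x^2\big)\,\big|\,y\big]&\le1,\label{e.mix1}\\
\E\big[\exp\big(\tfrac12\beta ad^2+\kappa\beta a\mathbf 1_{a\text{ irregular}}\big)\,\big|\,y\big]&\lesssim\sqrt\beta\,e^{2\beta(1-\cos s\cos y)}.\label{e.mix2}
\end{align}
\end{lem}

Given $(A,\vartheta,\vartheta')$, we sample the triples $(a_e,\alpha_e,d_e)$ independently from their conditional laws given $y_e$. An edge is called irregular if $a_e$ is. We write
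\[
(f,g):=\sum_ea_ef_eg_e,\qquad\|f\|^2:=(f,f),
\]
and a subscript on a norm restricts the sum. Orthogonality refers to this product. Differentiating \eqref{e.mix1} at $x=0$ gives
\begin{equation}\label{e.current}
\E[\,a_ed_e\,|\,A,\vartheta,\vartheta']=\tfrac12(\sin t'_e-\sin t_e).
\end{equation}
The left side of \eqref{e.mix2} is at most $e^{5\beta}$. By Jensen's inequality and conditional independence,
\begin{equation}\label{e.moments}
\E[\,a_e+(a_ed_e^2)^2\,|\,A,\vartheta,\vartheta']\lesssim1,\qquad
\E\big[e^{c\beta\|\lambda\|^2}\big]\le e^{C\beta|\lambda|^2}.
\end{equation}

We define the \emph{charge} $u:=\frac1{2\pi}\curl(2\alpha+2d+\lambda)$. Given $(A,s,a)$, the law of $(\alpha,u,d)$ has the following description. The $\alpha_e$ are weighted by symmetric measures. The charge ranges over all integer functions with zero sum that are congruent modulo $2$ to the integer function $\frac1{2\pi}\curl(2s+2A+\lambda)$. The form $d$ ranges over the affine space
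\begin{equation}\label{e.affine}
\curl d=\pi u-\curl\alpha-\tfrac12\curl\lambda,
\end{equation}
with weight $e^{-\beta\|d\|^2}$ times Lebesgue measure.

\subsection{Clusters and zones}\label{sec:clusters}

On irregular edges, let $a^\circ$ and $\alpha^\circ$ be multiples of $\e^2$ nearest to $a$ and $\alpha$. The \emph{mass} of a plaquette is $|u|+\sum(1+a_e^\circ)$, where the sum runs over its irregular edges. The mass of a set of plaquettes is the sum of their masses. Let $\gamma\in(0,1]$ be the universal exponent of Lemma~\ref{lem:hole} below, and set
\[
\nu:=\gamma/20,\qquad\ell_0:=\beta^{1/\nu},\qquad\ell_{k+1}:=\ell_k^{3/2},\qquad D_k:=\ell_k^{1+\nu}.
\]
Let $k_*$ be the first $k\ge0$ with $\ell_{k+1}>L$. A set is \emph{$r$-connected} if any two of its points are joined by a chain in the set with steps at most $r$.

Let $S_0$ be the set of plaquettes of positive mass. For $k<k_*$, we obtain $S_{k+1}$ from $S_k$ by removing those $\ell_{k+1}$-connected components which
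\begin{equation}\label{e.rule}
\text{are $\ell_k$-connected, have mass at most $\ell_k^\nu$, and have total charge zero.}
\end{equation}
These components are the \emph{ordinary clusters of level $k$}. If $S_{k_*}$ is not empty, we call it the \emph{residual cluster}, of level $k_*$. It also has total charge zero. An ordinary cluster of level $k$ has diameter at most $D_k$, and its distance to any other cluster of level at least $k$ exceeds $\ell_{k+1}$. For a cluster $i$ of level $k$, let $x_i$ be its first plaquette in a fixed ordering, and set
\[
R_i:=\ell_{k+1},\qquad B_i:=B(x_i,R_i).
\]
In particular, $B_i=\Tt$ for the residual cluster.

The two plaquettes adjacent to an irregular edge lie in the same cluster. We may therefore \emph{flip} a cluster, that is, change the signs of $u$ and $\alpha$ on it. A flip preserves masses and the parity of $u$. Each component examined in \eqref{e.rule} lies in a single cluster, so flips do not change the decomposition either.

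Let $\Fc$ be the $\sigma$-algebra generated by $A$, $s$, $a$, and $(u,\alpha)$ up to flips. We write the restriction of $(u,\alpha)$ to cluster $i$ as $\tau_i(u_i,\alpha_i)$, where $(u_i,\alpha_i)$ is $\Fc$-measurable and $\tau_i=\pm1$. If $(u_i,\alpha_i)=0$, then $\tau_i$ is an independent uniform sign. Choose $\Fc$-measurable forms $n_i$ with $\curl n_i=\pi u_i-\curl\alpha_i$. For an ordinary cluster of level $k$, we can arrange that
\begin{equation}\label{e.source}
\supp n_i\subset B(x_i,2D_k),\qquad\|n_i\|^2\lesssim\ell_k^{3\nu}\log\ell_k\lesssim\ell_k^{4\nu}.
\end{equation}
Indeed, $u_i$ is a sum of at most $\ell_k^\nu$ unit dipoles, effective resistances in a square of side $O(D_k)$ are $O(\log D_k)$, and $a\le\ell_k^\nu$ on $B(x_i,R_i/2)$. By \eqref{e.affine},
\begin{equation}\label{e.law}
d=-\tfrac12\lambda+\sum_i\tau_in_i+\bar w\quad\text{with $\bar w$ closed},
\end{equation}
and given $\Fc$, the pair $(\tau,\bar w)$ has density proportional to $e^{-\beta\|d\|^2}$.

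\medskip

Next we attach to each ordinary cluster a set of vertices $Z_i$, its \emph{zone}, by induction on the level. Among the zones of lower level, consider those that are maximal for inclusion. We let $Z_i$ be the union of $B(x_i,R_i/10)$ and of all such zones within distance $1$ of this ball. Then
\[
B(x_i,R_i/10)\subset Z_i\subset B(x_i,R_i/5).
\]
Two zones are either at distance at least $2$, or the one of lower level is contained in the other. We write $E(Z)$ for the set of edges with an endpoint in $Z$, and $\|\cdot\|_Z$ for $\|\cdot\|_{E(Z)}$. Disjoint zones have disjoint edge sets.

Let $P_Z$ be the orthogonal projection onto $\Vc_Z:=\{\nabla f:\supp f\subset Z\}$. A form $h$ is \emph{harmonic in $Z$} if $h\perp\Vc_Z$ and $\curl h=0$ on every plaquette whose four edges are in $E(Z)$.

\begin{lem}[Weighted hole-filling estimate]\label{lem:hole}
There is a universal $\gamma\in(0,1]$ with the following property. Let $Z=Z_i$ be a zone of level $k$, and set
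\[
\omega(e):=\max\Big\{1,\frac{\ell_{k+1}}{D_k+\dist(e,x_i)}\Big\}^{\gamma}.
\]
Then $\|\omega h\|_Z\lesssim\|h\|_Z$ for all $h$ harmonic in $Z$, and $\|\omega P_Zf\|\lesssim\|\omega f\|$ for all forms $f$.
\end{lem}

The \emph{type} $p$ of a cluster consists of its level, its plaquettes, the restriction $u_p$ of $u$ to it, its set $F_p$ of irregular edges, and the values of $a^\circ$ and $\alpha^\circ$ on $F_p$. Let $\Pc$ be the countable set of types that can occur. With $|u|_{-1}^2:=u\cdot(-\Delta)^{-1}u$ on the dual torus, set
\[
\en(p):=|u_p|_{-1}^2+\sum_{e\in F_p}a_e^\circ .
\]
Since $\sum|u_p|\le\sum u_p^2\le8|u_p|^2_{-1}$, the mass of $p$ is $O(\en(p))$. In particular $\en(p)\gtrsim1$.

\begin{lem}[Entropy and energy of clusters]\label{lem:count}
For all $x\in\Tt$,
\begin{equation}\label{e.count}
\sum_{p\in\Pc:\ x\in B_p}R_p^{20}\,\beta^{-C\en(p)}\le\beta^{-10}.
\end{equation}
For any family $I$ of clusters of one configuration, $|\sum_{p\in I}u_p|_{-1}^2\ge\frac12\sum_{p\in I}|u_p|_{-1}^2$.
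\end{lem}

\subsection{Linear response of the signs}\label{sec:response}

In this paragraph we condition on $\Fc$. Let $\Zc$ be a family of disjoint zones. Let $\Vc$ be a space of closed forms containing $\Vc_Z$ for all $Z\in\Zc$, and let $Q_\Vc$ be the orthogonal projection onto $\Vc^\perp$. Set
\[
U_Z:=\sum_{j:\,Z_j\subset Z}\tau_jn_j,\qquad U:=\sum_{Z\in\Zc}U_Z .
\]
By \eqref{e.source}, $U_{Z_i}$ is supported in $E(Z_i)$ and satisfies the crude bound
\begin{equation}\label{e.crude}
\|U_{Z_i}\|\le R_i^3 .
\end{equation}
For a form $g$, let $\E^g$ be the average over the signs in $U$ with weight $e^{-\beta\|Q_\Vc(g+U)\|^2}$. We define a non-negative symmetric operator by $\chi_gh:=2\beta\Cov^g(U,(U,h))$. Then
\begin{equation}\label{e.response}
\E^0[U]=0,\qquad\frac{\mathrm d}{\mathrm dr}\E^{g+rh}[U]=-\chi_{g+rh}Q_\Vc h .
\end{equation}
When $\Zc=\{Z\}$ and $\Vc=\Vc_Z$, we write $\chi^Z_g$. We say that $Z$ is \emph{$\delta$-good} if, for all forms $g$ and all $h$ harmonic in $Z$,
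\begin{equation}\label{e.good}
\|\chi_g^Zh\|^2\le\delta^2\big(\|h\|_Z^2-(h,\chi_g^Zh)\big).
\end{equation}
This implies $\|\chi^Z_gh\|\le\delta\|h\|_Z$. The stronger form \eqref{e.good} has the advantage that it passes to a family of zones without any loss in $\delta$, as we now show.

Assume that all $Z\in\Zc$ are $\delta$-good, with $\delta\le\frac12$. Let $\Wc$ be the orthogonal complement of $\bigoplus_{Z\in\Zc}\Vc_Z$ in $\Vc$. Its elements are harmonic in every $Z\in\Zc$. Let $\Pi$ be the projection onto $\Wc$, and set $Q_0:=1-\sum_{Z\in\Zc}P_Z$. The law of the signs is a marginal of the law of $(\tau,w)$, $w\in\Wc$, with weight
\begin{equation}\label{e.joint}
\exp\big(-\beta\|Q_0(g+U)+w\|^2\big).
\end{equation}
Given $w$, the zones are independent. The conditional covariance of $U$ is $X(w)/(2\beta)$, where $X(w):=\sum_{Z\in\Zc}\chi^Z_{g+w}$. The conditional mean $m(w)$ of $U$ has derivative $-X(w)v$ in the direction $v\in\Wc$. Hence $w$ has a density $e^{-2\beta H}$ with $\nabla^2H=1-\Pi X\Pi$, and $\frac12\le\nabla^2H\le1$ on $\Wc$.

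Let $\Lc:=-\frac1{2\beta}\Delta+\nabla H\cdot\nabla$, acting componentwise on functions of $w$. The Helffer--Sj\"ostrand formula \cite{HS,NS} states that, for Lipschitz functions $f,f'$ on $\Wc$,
\begin{equation}\label{e.HS}
2\beta\Cov^g(f,f')=\E^g\big[(\nabla f',(\Lc+\nabla^2H)^{-1}\nabla f)\big].
\end{equation}
The operator $\Lc$ is non-negative and self-adjoint on $L^2(e^{-2\beta H})$, so the inverse in \eqref{e.HS} has norm at most $2$.

\begin{lem}\label{lem:compose}
Assume that all $Z\in\Zc$ are $\delta$-good, with $\delta\le\frac12$. For every form $h$,
\begin{equation}\label{e.rep}
\chi_gh=\E^g[X(h+v)],\qquad\text{where}\quad(\Lc+1)v=\Pi X(h+v),
\end{equation}
and $\|\chi_gh\|\le2\sup_w\|X(w)h\|$. If $h\perp\Vc$ and $h$ is harmonic in every $Z\in\Zc$, then
\begin{equation}\label{e.compose}
\|\chi_gh\|^2\le\delta^2\big(\|h\|^2-(h,\chi_gh)\big).
\end{equation}
\end{lem}

\begin{proof}
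The law of total covariance and \eqref{e.HS} give \eqref{e.rep}, with the $\Wc$-valued function $v:=(\Lc+\nabla^2H)^{-1}\Pi Xh$. In $L^2$ we have $\|Xv\|\le\delta\|v\|\le2\delta\|Xh\|$, which gives the first bound. Under the additional assumptions, $h+v$ is harmonic in every $Z\in\Zc$. By Jensen's inequality and \eqref{e.good},
\[
\|\chi_gh\|^2\le\delta^2\E^g\big[(h+v,(1-X)(h+v))\big]=\delta^2\big(\|h\|^2-(h,\chi_gh)-\E^g[(v,\Lc v)]\big),
\]
where we used $(h,v)=0$ and \eqref{e.rep}. We conclude since $\Lc\ge0$.
\end{proof}

\begin{prop}\label{prop:good}
Every zone is $T$-good.
\end{prop}

\begin{proof}
Set $\eta_k:=C\beta\ell_k^{-5\nu}$ and $\delta_k:=3\sum_{l\le k}\eta_l$. Since $\ell_0^\nu=\beta$, we have $\delta_k\le T$. We show by induction that zones of level $k$ are $\delta_k$-good.

Let $Z=Z_i$ have level $k$. We take $\Vc=\Vc_Z$, and let $\Zc$ be the possibly empty family of maximal zones strictly contained in $Z$. Then $U_Z=\tau_in_i+U$. Let $h$ be harmonic in $Z$ and zero outside $E(Z)$, and abbreviate $\chi_r:=\chi_{g+rn_i}$.

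\step1 Weighted estimate.

The weight $\omega$ of Lemma~\ref{lem:hole} varies by a factor at most $2$ on $E(Z')$ for each $Z'\in\Zc$. Hence $\Pi=P_Z-\sum_{Z'}P_{Z'}$ is bounded for the norm $\|\omega\cdot\|$, and
\[
\|\omega X(h+v)\|\le2T\|\omega(h+v)\| .
\]
The operator $(\Lc+1)^{-1}$ is a contraction on $L^2$ and commutes with $\omega$. So \eqref{e.rep} gives $\|\omega v\|\lesssim T\|\omega(h+v)\|$ in $L^2$, and we absorb $v$ into the left side. With Lemma~\ref{lem:hole}, this yields
\begin{equation}\label{e.weighted}
\|\omega(h-Q_\Vc\chi_rh)\|\lesssim\|\omega h\|\lesssim\|h\| .
\end{equation}

\step2 Summation over $\tau_i$.

Let $p_\pm$ be the probability that $\tau_i=\pm1$. Conditioning on $\tau_i$ and using \eqref{e.response}, we find
\[
\chi^Z_gh=p_+\chi_1h+p_-\chi_{-1}h+2\beta p_+p_-(N,h)N,\qquad N:=\int_{-1}^1(n_i-\chi_rQ_\Vc n_i)\,\mathrm dr .
\]
The form $Q_\Vc n_i$ is harmonic in every $Z'\in\Zc$, because cluster $i$ stays away from these zones. Thus $\|N\|\le4\|n_i\|$ by \eqref{e.compose}. By symmetry and \eqref{e.weighted},
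\[
|(N,h)|=\Big|\int_{-1}^1(n_i,h-Q_\Vc\chi_rh)\,\mathrm dr\Big|\lesssim\Big(\frac{D_k}{\ell_{k+1}}\Big)^\gamma\|n_i\|\|h\|\le\ell_k^{-9\nu}\|n_i\|\|h\| .
\]
By \eqref{e.source}, the last term of $\chi^Z_gh$ therefore has norm at most $\eta_k\|h\|$. In particular, $q:=\|h\|^2-(h,\chi_g^Zh)\ge\frac12\|h\|^2$. By \eqref{e.compose} and the concavity of the square root,
\[
\|\chi^Z_gh\|\le\delta_{k-1}\big(q+\eta_k\|h\|^2\big)^{1/2}+\eta_k\|h\|\le(\delta_{k-1}+3\eta_k)\sqrt q .\qedhere
\]
\end{proof}

A family $I$ of clusters is \emph{saturated} if it contains the residual cluster whenever there is one, and if $i\in I$ and $Z_i\subset Z_j$ imply $j\in I$. Let $Q$ be the projection onto the orthogonal complement of all closed forms. For an ordinary cluster $j$, set
\[
\Lambda_j:=\beta^2R_j^{13}|\lambda|_{B_j}^2,
\]
and set $\Lambda_j:=1$ for the residual cluster.

\begin{prop}\label{prop:cond}
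Let $I$ be an $\Fc$-measurable saturated family, and set $n_I:=\sum_{i\in I}\tau_in_i$. Let $\E_I$ and $\Var_I$ denote conditioning on $\Fc$ and $(\tau_i)_{i\in I}$. If $\curl\zeta$ is supported on the plaquettes of $I$, then
\begin{equation}\label{e.cond1}
|\E_I[(d-Qn_I,\zeta)]|\le(T\|Qn_I\|+\|\lambda\|)\|\zeta\|,\qquad\Var_I[(d,\zeta)]\le T\|\zeta\|^2 .
\end{equation}
Moreover,
\begin{equation}\label{e.cond2}
\|\E_I[d]\|^2\lesssim\|Qn_I\|^2+\|\lambda\|^2+\sum_{j\notin I}\Lambda_j .
\end{equation}
\end{prop}

\begin{proof}
Let $\Vc$ be the space of all closed forms, and let $\Zc$ consist of the maximal zones among $(Z_j)_{j\notin I}$. Since $I$ is saturated, $U=\sum_{j\notin I}\tau_jn_j$, and no plaquette of $I$ touches a zone of $\Zc$. Set $g:=n_I-\frac12\lambda$. By \eqref{e.law}, the signs in $U$ are distributed according to $\E^g$. Moreover, $d$ is the sum of $Q(g+U)$ and an independent centered Gaussian vector in $\Vc$ with covariance $T/2$. By \eqref{e.response},
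\[
\E_I[U]=-\int_0^1\chi_{rg}Qg\,\mathrm dr .
\]
The form $Q\zeta$ is harmonic in every $Z\in\Zc$. Thus $\|\chi_{rg}Q\zeta\|\le T\|\zeta\|$ by Proposition~\ref{prop:good} and \eqref{e.compose}. As $\chi_{rg}$ is symmetric, \eqref{e.cond1} follows.

For \eqref{e.cond2}, write $Qg=Qn_I+\frac12\Pi\lambda-\frac12Q_0\lambda$. The first two terms are harmonic in every $Z\in\Zc$, so $X$ multiplies their norms by at most $T$. For the third, \eqref{e.crude} and the bound $a\le R_j$ on $E(Z_j)$ give $\|XQ_0\lambda\|^2\le4\sum_{j\notin I}\Lambda_j$. We conclude by the first bound of Lemma~\ref{lem:compose}.
\end{proof}

\section{Control of defects and of currents}\label{sec:current}

\subsection{General strategy}

Let $K=c_0/(T+\sigma^2)$ with $c_0\le\frac14$. Then $K\le\min\{\beta,\sigma^{-2}\}$. By taking $C_0$ large, we may assume that $K/\log\beta$ is as large as we need. The constants $c,C$ of this section do not depend on $c_0$. We work under the a priori assumption
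\begin{equation}\label{e.apriori}
\sup_{|\zeta|=1}\E\big[\exp\big(K(\zeta\cdot\sin t)^2\big)\big]\le4,
\end{equation}
and show that the constant $4$ can be replaced by $2$. Note that \eqref{e.apriori} says nothing about the second replica, whose disorder is shifted.

Let $I$ be a non-empty set of types that can occur simultaneously. Let $G_I$ be the event that $I$ is the set of types of a saturated family. Set $F:=\bigcup_{p\in I}F_p$ and $u_I:=\sum_{p\in I}u_p$. In what follows we put $a^\circ:=1$ and $\alpha^\circ:=0$ outside $F$. Let $\rho$ be the form that minimizes $\sum_ea_e^\circ\rho_e^2$ under the constraint
\begin{equation}\label{e.rho}
\curl(\rho+\alpha^\circ)=\pi u_I .
\end{equation}
This form is deterministic. Since $\pi|u_I|_{-1}\le|\rho+\alpha^\circ|$, Lemma~\ref{lem:count} gives
\begin{equation}\label{e.energy}
\en_I:=\sum_{e}a^\circ_e\rho_e^2+\kappa\sum_{e\in F}a^\circ_e\ \gtrsim\ \sum_{p\in I}\en(p).
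\end{equation}
We set $\en_\emptyset:=0$.

\begin{prop}[Peierls estimate]\label{prop:peierls}
Assume \eqref{e.apriori}. Then
\begin{equation}\label{e.peierls}
\Pm[G_I]\le\exp\big(CK|\lambda|^2-cK\en_I\big).
\end{equation}
For every finite set $J\subset\Pc$,
\begin{equation}\label{e.peierls2}
\Pm[\text{all types in $J$ occur}]\le e^{CK|\lambda|^2}\prod_{p\in J}e^{-cK\en(p)} .
\end{equation}
\end{prop}

This controls the sensitivity to the disorder of the free energy difference
\[
\Phi_\lambda(A):=T\log\mathsf Z(A+\lambda)-T\log\mathsf Z(A).
\]

\begin{prop}[Sensitivity estimate]\label{prop:sens}
Assume \eqref{e.apriori}. Then
\[
\E\big[\exp(cK|\nabla\Phi_\lambda|^2)\big]\le\exp(CK|\lambda|^2+T).
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:peierls}}\label{sec:peierls}

We split the proof into four steps, and write $\en:=\en_I$.

\step1 Local energy of the first replica.

We claim that for every set $F$ of edges,
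\begin{equation}\label{e.local}
\E\Big[\exp\Big(cK\sum_{e\in F}W(t_e)\Big)\Big]\le C^{|F|}.
\end{equation}
The point is to exclude angles near $\pi$, which the current does not see. By the recurrence of $\Z^2$, there are a universal $r_0$ and a function $\eta$ supported in $B(e,r_0)$ such that $\eta=1$ at both endpoints of $e$ and $|\nabla\eta|^2\le1$.

Suppose first that $A=0$ and $\sin t=0$ on $B(e,r_0+2)$, and that $\cos t_e=-1$. After a rotation, $\theta\in\{0,\pi\}$ on this ball. For $f:=\eta\cos\theta$, we then have
\[
\sum_{e'}(\nabla f)_{e'}^2\cos t_{e'}\le|\nabla\eta|^2-4<0 .
\]
So adding a small multiple of $\nabla f$ to $t$ strictly increases $\sum\cos t$. By compactness, there is a universal $c_1>0$ with the following property. If $\cos t_e\le0$, then either $\sum_{B(e,r_0+2)}(\sin^2t+A^2)\ge c_1$, or the event
\[
H_e:=\Big\{\textstyle\sum\cos(t+\nabla f)\ge\sum\cos t+c_1\text{ for some $f$ supported in }B(e,r_0)\Big\}
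\]
occurs. If $\cos t_e\ge0$, then $W(t_e)\le\sin^2t_e$. Hence, for a deterministic set $F'$ with $|F'|\lesssim|F|$,
\[
\sum_{F}W(t)\lesssim\sum_{e\in F}\mathbf 1_{H_e}+\sum_{F'}\sin^2t+\sum_{F'}A^2 .
\]

Given $A$ and the spins outside $B(e,r_0)$, the spins inside follow a Gibbs measure of bounded dimension with a Lipschitz energy. So $H_e$ has conditional probability at most $Ce^{-c_1\beta/2}$. These events are conditionally independent for balls at distance at least $3$, and $F$ splits into boundedly many such families.

By \eqref{e.apriori} and Herbst's argument, both $V=\sin t$ and $V=A$ satisfy $\E[e^{\zeta\cdot V}]\le4e^{|\zeta|^2/K}$ for all $\zeta$. Integrating over a Gaussian $\zeta$ supported in $F'$ gives $\E[e^{cK|V|^2_{F'}}]\le C^{|F'|}$. H\"older's inequality now yields \eqref{e.local}.

\step2 The difference of the replicas is close to $\rho$.

In this step and the next, $C'$ denotes constants that do not depend on $\e$. We work on $G_I$, and also write $I$ for the corresponding family of clusters.

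An irregular edge outside $F$ belongs to an ordinary cluster $j\notin I$. In $Z_j$, the form $\rho$ is closed and has zero unweighted divergence, so its components are discrete harmonic functions. The mean value inequality gives $\rho^2\le C'R_j^{-2}|\rho|^2_{E(Z_j)}$ on cluster $j$. Zones of the same level are disjoint, and therefore
\begin{equation}\label{e.carleson}
\sum_{e\notin F\text{ irregular}}a_e\rho_e^2\le C'\sum_k\ell_k^\nu\ell_{k+1}^{-2}|\rho|^2\le\e^2\en .
\end{equation}
On all other edges $|a-a^\circ|\le\e$. In particular $\|\rho\|^2\le2\en$. For closed $w$, the minimality of $\rho$ and \eqref{e.carleson} give
\[
|(\rho,w)|=\Big|\sum(a-a^\circ)\rho w\Big|\le C'\e\sqrt\en\,\|w\| .
\]
By \eqref{e.rho}, we also have $\|Q\rho-Qn_I\|^2\le\|\alpha-\alpha^\circ\|_F^2\le C'\e^2\en$. Thus
\begin{equation}\label{e.close}
\|\rho-Qn_I\|\le C'\e\sqrt\en,\qquad\|Qn_I\|^2\le C'\en .
\end{equation}

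Let $G':=G_I\cap\{\|\lambda\|^2\le\e^2\en\}$. This event is determined by $\Fc$ and the signs of the clusters whose plaquettes are prescribed by $I$. We apply \eqref{e.cond1} to forms $\zeta$ supported in $F$ and to $\zeta=\rho\mathbf 1_{F^c}$. Together with \eqref{e.close}, this gives on $G'$
\[
\E_I\big[\|d-\rho\|_F^2\big]\le C'\e^2\en+T|F|,\qquad
\E_I\big[(d-\rho,\rho\mathbf 1_{F^c})^2\big]\le C'\e^2\en^2+2T\en .
\]
Recall that $1+|F|\lesssim\en$, and that $T$ is small in terms of $\e$. By Markov's inequality, $\Pm[G']\le2\Pm[G'']$, where
\[
G'':=G_I\cap\big\{\|d-\rho\|_F^2+|(d-\rho,\rho\mathbf 1_{F^c})|\le C'\e\en\big\}.
\]

\step3 Removing the clusters from the second replica.

By \eqref{e.rho}, the deterministic form $\xi:=2(\rho+\alpha^\circ)$ defines an element of $\Gc$. Consider the random variables
\begin{gather*}
\Gamma_1:=\sum_E\big(\cos(t'-\xi)-\cos t'\big),\qquad
\Gamma_2:=\sum_{F^c}\big(\rho(ad-\cos s\sin y)-\tfrac1{20}(a+1)\rho^2\big),\\
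\Gamma_3:=\sum_F\big(\tfrac12ad^2+\kappa a\mathbf 1_{a\text{ irregular}}-W(t)-W(t')\big),\\
\Gamma_4:=\sum_FW(t),\qquad\Gamma_5:=\Big|\sum_{F^c}\rho\sin t\Big| .
\end{gather*}
The invariance of Haar measure gives $\E[e^{\beta\Gamma_1}]=1$, whatever the shift $\lambda$. By \eqref{e.mix1} with $x=\rho_e/10$, we have $\E[e^{\beta\Gamma_2/5}]\le1$. By \eqref{e.trig} and \eqref{e.mix2}, we have $\E[e^{\beta\Gamma_3}]\le(C\beta)^{|F|}$. We control $\Gamma_4$ by \eqref{e.local}, and $\Gamma_5$ by \eqref{e.apriori} and $|\rho|^2_{F^c}\le\en$. Altogether,
\begin{equation}\label{e.five}
\Pm\big[\max_m\Gamma_m\ge\e\en\big]\lesssim(C\beta)^{|F|}e^{-cK\en}.
\end{equation}

We claim that $G''$ is contained in this event. Suppose that $G''$ occurs and that $\Gamma_2,\dots,\Gamma_5$ are less than $\e\en$. On $F^c$, Taylor's formula and \eqref{e.trig} give
\[
\cos(t'-2\rho)-\cos t'\ge2\rho\sin t+4\rho\cos s\sin y-2\rho^2 .
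\]
By the bounds on $\Gamma_2$, $\Gamma_5$, and $(d-\rho,\rho\mathbf 1_{F^c})$, the edges of $F^c$ contribute to $\Gamma_1$ at least
\[
\sum_{F^c}\big(4a-\tfrac15(a+1)-2\big)\rho^2-C'\e\en\ \ge\ \sum_{F^c}\rho^2-C'\e\en .
\]
On $F$ we have $t'-\xi=t+2(d-\rho)+2(\alpha-\alpha^\circ)$ modulo $2\pi$, so that
\[
\cos(t'-\xi)-\cos t'\ge W(t')-2W(t)-8(d-\rho)^2-8\e^4 .
\]
We use the bounds on $\Gamma_3$, $\Gamma_4$, and $\|d-\rho\|_F$, together with $\frac12d^2\ge\frac14\rho^2-\frac12(d-\rho)^2$ and $\e^4|F|\le C'\e^2\en$. They show that the edges of $F$ contribute at least $\sum_F(\frac14a\rho^2+\kappa a)-C'\e\en$.

Hence $\Gamma_1\ge(\frac15-C'\e)\en$. We now fix $\e$ so small that $\frac15-C'\e\ge\e$. This proves the claim.

\step4 Conclusion.

By \eqref{e.moments} and $K\le\beta$, we have $\Pm[\|\lambda\|^2>\e^2\en]\le\exp(CK|\lambda|^2-cK\en)$. We combine this with Steps~2 and~3. Since $1+|F|\lesssim\en$ and $K/\log\beta$ is large, the prefactor in \eqref{e.five} is absorbed, and \eqref{e.peierls} follows.

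Suppose that all types in $J\ne\emptyset$ occur, and let $I$ be the smallest saturated family containing them. Each $p'\in I\setminus J$ satisfies $x_p\in B_{p'}$ for some $p\in J$. We sum \eqref{e.peierls} over all such $I$, using \eqref{e.energy}. By \eqref{e.count}, the choice of $I\setminus J$ contributes a factor at most $\exp(|J|\beta^{-10})$. This gives \eqref{e.peierls2}.\qed

\subsection{Proof of Proposition~\ref{prop:sens}}

Let $I$ be the family of clusters with $\Lambda_j\ge1$. It is $\Fc$-measurable. It is saturated, because $Z_i\subset Z_j$ implies $R_i\le R_j$ and $B_i\subset B_j$. By \eqref{e.current},
\[
\zeta\cdot\nabla\Phi_\lambda=\E[\zeta\cdot(\sin t'-\sin t)\,|\,A]=2\E\big[(\E_I[d],\zeta)\,\big|\,A\big].
\]
By \eqref{e.moments}, we have $\E[\|\zeta\|^2|A]\lesssim|\zeta|^2$. The Cauchy--Schwarz inequality, \eqref{e.cond2}, and \eqref{e.close} then yield
\[
|\nabla\Phi_\lambda|^2\lesssim\E\Big[\|\lambda\|^2+\en_I+\sum_{j\notin I}\Lambda_j\,\Big|\,A\Big].
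\]
By the inequalities of Jensen and H\"older, we may bound the exponential moments of the three terms separately. The first is covered by \eqref{e.moments}.

For the second, we sum \eqref{e.peierls} over the possible values of $I$, using \eqref{e.energy} and $\Lambda_p\ge1$ on $I$. For the third, we use $e^{c'K\Lambda}\le1+\Lambda e^{c'K}$ for $0\le\Lambda\le1$, expand the product over $j\notin I$, and apply \eqref{e.peierls2}. For small $c'$, we find that $\E[\exp(c'K\en_I)]$ and $\E[\exp(c'K\sum_{j\notin I}\Lambda_j)]$ are both at most
\[
1+e^{CK|\lambda|^2}\sum_{J\ne\emptyset}\ \prod_{p\in J}\Lambda_pe^{-cK\en(p)}\le\exp\Big(CK|\lambda|^2+\sum_{p\in\Pc}\Lambda_pe^{-cK\en(p)}\Big).
\]
By \eqref{e.count}, the last sum is at most $\beta^{-8}(1+|\lambda|^2)$.\qed

\subsection{Proof of Theorem~\ref{th:current}}\mbox{}

\step1 Buckling.

Assume \eqref{e.apriori}. The logarithmic Sobolev inequality tensorizes. By a theorem of Bobkov and G\"otze \cite[Theorem~2.1]{BG}, it implies that every Lipschitz function $f$ of $A$ satisfies
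\[
\E[e^{f-\E f}]\le\E[e^{\sigma^2|\nabla f|^2}] .
\]
Set $K':=\min\{\beta,c\sqrt K/\sigma\}$ with $c$ small. Then $K'/K\ge\min\{1/c_0,c/\sqrt{c_0}\}$, which is large if $c_0$ is small. Proposition~\ref{prop:sens} gives
\[
\E\big[e^{K'(\Phi_\lambda-\E\Phi_\lambda)}\big]\le e^{CK|\lambda|^2+T}.
\]
To bound the mean, write $\Phi_\lambda=\lambda\cdot\langle\sin t\rangle_A+\int_0^1\lambda\cdot\nabla\Phi_{r\lambda}\,\mathrm dr$. The first term is centered, by the symmetry $(A,\vartheta)\mapsto(-A,-\vartheta)$. By Proposition~\ref{prop:sens} and Jensen's inequality, $\E[|\nabla\Phi_{r\lambda}|^2]\lesssim|\lambda|^2+T/K$. Hence $|\E\Phi_\lambda|\lesssim|\lambda|^2+T/K$, and
\[
\E[e^{K'\Phi_\lambda}]\le Ce^{CK'|\lambda|^2}.
\]
By periodicity in each $\lambda_e$, this holds for all $\lambda\in\R^E$.

Since $\cos(t-\lambda)-\cos t\ge\lambda\sin t-\frac12\lambda^2$, we have $\langle e^{\beta\lambda\cdot\sin t}\rangle_A\le\exp(\beta\Phi_\lambda+\frac\beta2|\lambda|^2)$. As $K'\le\beta$, Jensen's inequality gives
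\[
\E[e^{K'\lambda\cdot\sin t}]\le Ce^{CK'|\lambda|^2}\qquad\text{for all }\lambda .
\]
It follows that $\E[\exp(cK'(\zeta\cdot\sin t)^2)]\le C$ for $|\zeta|=1$. So the left side of \eqref{e.apriori} is at most $C^{K/(cK')}$. We fix $c_0$ so small that this is at most $2$.

\step2 Continuity argument.

For $\varsigma\in[0,1]$, the disorder $\varsigma A$ satisfies Hypothesis~\ref{hyp} with the same $\sigma$. The left side of \eqref{e.apriori} depends continuously on $\varsigma$, and by Step~1 it avoids the interval $(2,4]$.

The Fourier coefficients of $e^{\beta\cos}$ are positive, so $\mathsf Z(\lambda)\le\mathsf Z(0)$. Thus $\langle e^{\beta\lambda\cdot\sin t}\rangle_0\le e^{\beta|\lambda|^2/2}$, and at $\varsigma=0$ the left side of \eqref{e.apriori} is at most $(1-2KT)^{-1/2}\le2$. It is therefore at most $2$ at $\varsigma=1$. The bound on $\E[W(t_e)]$ follows from \eqref{e.local} and Jensen's inequality.\qed

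\section{Fluctuations and decay of correlations}\label{sec:decay}

\subsection{Proof of Theorem~\ref{th:poincare}}

We take $\lambda=0$ and set $\tilde Y:=Y(\vartheta)-Y(\vartheta')$. By Theorem~\ref{th:current}, Proposition~\ref{prop:peierls} now holds unconditionally.

\step1 Reduction to two replicas.

The disorder satisfies the Poincar\'e inequality with constant $\sigma^2$. By \eqref{e.current},
\[
\zeta\cdot\nabla_A\langle Y\rangle_A=\tfrac\beta2\E[\tilde Y\,\zeta\cdot(\sin t-\sin t')\,|\,A]=-\beta\E[\tilde Y(d,\zeta)\,|\,A] .
\]
Using $\E[\|\zeta\|^2|A]\lesssim|\zeta|^2$ as before, we obtain
\begin{equation}\label{e.var}
\Var[Y]\lesssim\E\Big[\E[\tilde Y^2|\Fc]+\sigma^2\beta^2\big\|\E[\tilde Yd\,|\Fc]\big\|^2\Big].
\end{equation}
By \eqref{e.peierls2} and \eqref{e.count}, a residual cluster exists with probability at most $\beta^{-10}L^{-20}$. By \eqref{e.moments}, $\E[\|d\|^4]\lesssim L^4$. So this event contributes $O(TL^{-2})$ to \eqref{e.var}, which is $O(T/|\Omega|)$.

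\step2 Conditional estimates.

We condition on $\Fc$, without displaying it, and assume that there is no residual cluster. Changing the sign of $(\tau,\bar w)$ in \eqref{e.law} preserves the law and exchanges $\vartheta$ and $\vartheta'$. Hence $\tilde Y$ is centered.

We use Section~\ref{sec:response} with $g=0$, with $\Zc$ the family of maximal zones, and with $\Vc$ the space of all closed forms. Write $\bar w=w+\sum_{Z\in\Zc}w_Z$, where $w\in\Wc$ and $w_Z\in\Vc_Z$. Then $(\tau,w)$ has the law \eqref{e.joint}. Given $w$, the blocks $((\tau_j)_{Z_j\subset Z},w_Z)$, $Z\in\Zc$, are independent.

Changing the block of $Z_i$ changes $\vartheta$ and $\vartheta'$ by elements of $\Gc$ supported in $B(x_i,R_i/4)$. Since $R_i\le L$, these are gradients of functions supported in $B_i$. So $\tilde Y$ changes by at most $2|B_i\cap\Omega|/|\Omega|$. Set
\[
O^2:=\sum_{Z_i\in\Zc}R_i^6\frac{|B_i\cap\Omega|^2}{|\Omega|^2},\qquad
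N^2:=\E\big[|\partial Y|^2(\vartheta)+|\partial Y|^2(\vartheta')\big]+\beta^2O^2 .
\]
By the Efron--Stein inequality, the independence of the blocks, and \eqref{e.crude},
\[
\Var[\tilde Y|w]+\|\Cov(\tilde Y,U|w)\|^2\lesssim O^2 .
\]
The function $\bar Y(w):=\E[\tilde Y|w]$ has gradient $\E[\nabla_w\tilde Y|w]-2\beta\Pi\Cov(\tilde Y,U|w)$. Hence $\E[\|\nabla\bar Y\|^2]\lesssim N^2$. Let $v:=(\Lc+\nabla^2H)^{-1}\nabla\bar Y$. Then \eqref{e.HS} gives
\[
\Var[\bar Y]\lesssim TN^2,\qquad2\beta\|\Cov(\bar Y,m)\|=\|\E[Xv]\|\lesssim N .
\]
Finally, $d=QU+(1-Q)d$, where the second term is Gaussian and independent of $\tau$. Gaussian integration by parts gives $\beta\|\E[\tilde Y(1-Q)d]\|\lesssim N$. Altogether,
\[
\E[\tilde Y^2]\lesssim TN^2,\qquad\beta^2\|\E[\tilde Yd]\|^2\lesssim N^2 .
\]

\step3 Conclusion.

We insert these bounds into \eqref{e.var}. It remains to note that, by \eqref{e.peierls2} and \eqref{e.count},
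\[
\beta^2\E[O^2]\lesssim\frac{\beta^2}{|\Omega|^2}\sum_{x\in\Omega}\ \sum_{p:\,x\in B_p}R_p^8e^{-cK\en(p)}\lesssim\frac1{|\Omega|}.
\]
This proves the theorem.\qed

\subsection{Proof of Theorem~\ref{th:main}}

Fix $z$ and consider the field $S_x:=e^{i(\theta_{x+z}-\theta_x)}$ on $\Tt$. Its law is invariant under translations and under complex conjugation. Its mean is $G:=\E[\cos(\theta_z-\theta_0)]$. For $r=2^k\le|z|$, let $m_k(x)$ be the average of $S$ over $x+[0,r)^2$, and set
\[
M_k:=\E[|m_k(0)|^2],\qquad b_k:=(T+\sigma^2)^{1/2}\sum_{l=0}^k2^{l-k}M_l^{1/2}.
\]
Note that $M_0=1$.

\step1 Concentration of block averages.

Let $|x|\le r$. Let $\Psi:\mathbb C^2\to\R$ have a universal Lipschitz constant and be invariant under a common rotation of its arguments. We claim that
\begin{equation}\label{e.block}
\Var[\Psi(m_k(0),m_k(x))]\lesssim b_k^2,\qquad\text{and}\qquad\Var[m_k(0)]\lesssim b_k^2\quad\text{if }|z|\le2r .
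\end{equation}

Let $w$ be closed with $|w|=1$. The derivative of $S_x$ in the direction $w$ is $if_xS_x$, where $f_x$ is the sum of $w$ along a path from $x$ to $x+z$ in $\Z^2$. We have $\nabla f=w(\cdot+z)-w$, so $|\nabla f|\le2$. Let $\bar f(x)$ be the average of $f$ over $x+[0,r)^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e.fbar}
|\bar f(x)-\bar f(0)|\lesssim|x|/r,\qquad|\bar f(0)|\lesssim|z|/r .
\end{equation}

We expand $f-\bar f(x)$ in martingale differences along the dyadic partitions of $x+[0,r)^2$, as in the multiscale Poincar\'e inequality of \cite{AKM}. The difference at scale $2^l$ is constant on the squares of side $2^l$. By Poincar\'e's inequality, its root mean square is $O(2^{l-k})$. So the derivative of $m_k(x)$ is $i\bar f(x)m_k(x)+O(N(x))$, where
\[
N(x):=\sum_{l=0}^k2^{l-k}\Big(4^{l-k}\sum_{x'}|m_l(x')|^2\Big)^{1/2}
\]
and $x'$ runs over the lower left corners of these squares. We have $|m_k(x)|\le N(x)$ and $(T+\sigma^2)(\E[N(x)^2]+r^{-2})\lesssim b_k^2$.

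By \eqref{e.fbar} and the invariance of $\Psi$, each observable in \eqref{e.block} satisfies $|\partial Y|\lesssim N(0)+N(x)$. Up to additive and universal multiplicative constants, Theorem~\ref{th:poincare} applies to its real and imaginary parts. Here $\Omega$ is the union of the two squares and of their translates by $z$. This proves \eqref{e.block}.

\step2 Proof that $M_k-M_{k+1}\lesssim b_k^2$.

By stationarity, it suffices to show that
\begin{equation}\label{e.neighbor}
\E[|m_k(0)-m_k(r\mathrm e)|^2]\lesssim b_k^2
\end{equation}
for both coordinate vectors $\mathrm e$. For $k=0$, this follows from $\E[W(\vartheta_e)]\lesssim\E[W(t_e)]+\sigma^2$ and Theorem~\ref{th:current}.

Let $k\ge1$, and set $m:=m_k(0)$ and $m':=m_k(\frac r2\mathrm e)$. The variables
\[
Y_1:=|m|-|m'|,\qquad Y_2:=\frac{\operatorname{Im}(\bar mm')}{(|m|^2+|m'|^2)^{1/2}}
\]
are centered, by translation and conjugation invariance respectively. By \eqref{e.block}, they are $O(b_k)$ in $L^2$. Since $\min_\pm|m\pm m'|\le|Y_1|+2|Y_2|$, we get $\E[\min_\pm|m\pm m'|]\lesssim b_k$.

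By \eqref{e.block} again, $|m+m'|$ and $|m-m'|$ are within $O(b_k)$ of their means in $L^2$. So $\E[|m\pm m'|]\lesssim b_k$ for a deterministic choice of sign. For either sign, stationarity and the triangle inequality give $\E[|m_k(0)-m_k(r\mathrm e)|]\lesssim b_k$. One more application of \eqref{e.block} yields \eqref{e.neighbor}.

\step3 Lower bound.

If $M_{l+1}\ge\frac12M_l$ for all $l<k$, then $b_k^2\lesssim(T+\sigma^2)M_k$. Since $T+\sigma^2$ is small, Step~2 gives by induction
\[
M_{k+1}\ge\big(1-C(T+\sigma^2)\big)M_k\ge\tfrac12M_k .
\]
Choose $k$ with $2^k\le|z|<2^{k+1}$. By the second estimate in \eqref{e.block},
\[
G^2=M_k-\Var[m_k(0)]\ge\tfrac12M_k\ge\tfrac12|z|^{-C(T+\sigma^2)} .
\]
The same bound holds for the disorder $\varsigma A$, $\varsigma\in[0,1]$, and $G$ is continuous in $\varsigma$. At $\varsigma=0$, the character expansion gives $G\ge0$. Hence $G>0$ for all $\varsigma$, and the lower bound follows.

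\step4 Upper bounds.

Let $\varphi$ be the potential of the unit current between $z$ and $0$ on $\Tt$. The standard estimates for the Green function give
\[
|\nabla\varphi|^2=\varphi_z-\varphi_0=\tfrac1\pi\log|z|+O(1),\qquad\sum_e(\nabla\varphi)_e^4\lesssim1 .
\]
The complex shift $\theta\mapsto\theta+iT\varphi$ of McBryan and Spencer \cite{MS} gives, for every $A$,
\[
|\langle S_0\rangle_A|\le\exp\Big(-T(\varphi_z-\varphi_0)+\beta\sum_e\big(\cosh(T(\nabla\varphi)_e)-1\big)\Big)\lesssim|z|^{-\frac T{2\pi}} .
\]
For Gaussian $A$, write $A=A^\perp+\nabla\psi$ with $A^\perp$ divergence-free. Then $\langle S_0\rangle_A=e^{i(\psi_z-\psi_0)}\langle S_0\rangle_{A^\perp}$. The variable $\psi_z-\psi_0$ is centered Gaussian with variance $\sigma^2|\nabla\varphi|^2$, and it is independent of $A^\perp$. Averaging over it gives the extra factor $O(|z|^{-\sigma^2/(2\pi)})$.\qed

\appendix

\section{Proofs of the auxiliary lemmas}

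\subsection{Proof of Lemma~\ref{lem:mixture}}

Let $b:=2\beta\cos s\in[0,2\beta]$ and $f_b(y):=e^{b\cos y}/(2\pi I_0(b))$, where $I_k$ is the modified Bessel function. Let $V_S$ be the density of a centered Gaussian of variance $S$ modulo $2\pi$, with $V_\infty$ uniform. Hartman and Watson \cite{HW} proved that $f_b=\E[V_S]$ for some random variable $S\in(0,\infty]$. Equivalently, $\E[e^{-k^2S/2}]=I_k(b)/I_0(b)$ for $k\in\Z$.

Set $S_1:=1/(2\beta(1-\e))$ and $a:=1/(2\beta\min\{S,S_1\})$. Given $S$, let $\alpha$ be a centered Gaussian of variance $(S-S_1)_+$ modulo $2\pi$. Then $y$ has density $f_b$. Shifting $d$ by $x$ gives
\[
\E\big[e^{2\beta adx-\beta ax^2}\,\big|\,y\big]=\frac{f_b(y-x)}{f_b(y)}\le e^{bx\sin y+\beta x^2},
\]
which is \eqref{e.mix1}.

We turn to \eqref{e.mix2}. Summing over the values of $d$ congruent to $y-\alpha$, we bound its left side by $Cf_b(y)^{-1}\E[\sqrt{\beta a}\exp(\kappa\beta a\mathbf 1_{a\text{ irregular}})]$. It therefore suffices to prove that
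\[
I_0(b)\,\E\big[\sqrt a\exp(\kappa\beta a\mathbf 1_{a\text{ irregular}})\big]\lesssim e^{2\beta}.
\]
Regular values are covered by $I_0(b)\le e^{2\beta}$. For the others, set $x:=\sqrt\e$.

The value $a=1-\e$ corresponds to $S\ge S_1$. Since $V_S(x)\ge e^{-x^2/(2S)}V_S(0)\ge\frac1{2\pi}e^{-x^2/(2S)}$,
\[
I_0(b)\,\Pm[S\ge S_1]\le e^{\beta(1-\e)x^2+b\cos x}\le e^{2\beta-2\kappa\beta}.
\]
For $a>1+\e$ we have $S=1/(2\beta a)\le1$. We use $\sum_kI_k(b)e^{kx}=e^{b\cosh x}$ and $\sum_ke^{kx-k^2S/2}\ge e^{x^2/(2S)-S/8}$ to get
\[
I_0(b)\,\E\big[e^{\e\beta a}\mathbf 1_{a>1+\e}\big]\le2e^{2\beta\cosh x}\le2e^{2\beta+\e\beta(1+\e/10)}.
\]
Since $\e(a-1-\frac\e{10})\ge2\kappa a$ for $a>1+\e$, and $\sqrt a\le e^{\kappa\beta a}$, the claim follows.\qed

\subsection{Proof of Lemma~\ref{lem:hole}}

Write $B_r:=B(x_i,r)$. For $D_k\le r\le R_i/10$, the irregular edges of $B_r$ belong to cluster $i$ or to clusters of level $l<k$. By separation, $O(r^2\ell_{l+1}^{-2})$ clusters of level $l$ meet $B_r$. Hence
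\begin{equation}\label{e.average}
\sum_{e\in B_r}a_e\lesssim r^2+\ell_k^\nu+r^2\sum_{l<k}\ell_l^\nu\ell_{l+1}^{-2}\lesssim r^2 .
\end{equation}
The constant is uniform in $\nu\le1$, so the definition of $\nu$ in terms of $\gamma$ is not circular.

Let $h$ be harmonic in $B_R$ with $R\le R_i/10$, and let $D_k\le r\le R/4$. Then $h=\nabla f$ on $B_{3r}$. Since $a\ge\frac12$, there is a radius $r'\in[2r,3r]$ such that the squared oscillation of $f$ on the boundary of $B_{r'}$ is $O(\|h\|^2_{B_{3r}\setminus B_r})$. By the maximum principle, the same bound holds on all of $B_{r'}$. Caccioppoli's inequality and \eqref{e.average} then give
\[
\|h\|_{B_r}^2\le C\big(\|h\|^2_{B_{3r}}-\|h\|^2_{B_r}\big).
\]
We add $C\|h\|^2_{B_r}$ to both sides and iterate. For a universal $\gamma\in(0,1]$, this yields
\begin{equation}\label{e.morrey}
\|h\|_{B_r}\lesssim(r/R)^{2\gamma}\|h\|_{B_R}\qquad\text{for }D_k\le r\le R .
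\end{equation}

Let $n$ be the largest integer with $2^nD_k\le R_i/10$. Partition the edges into $E_0:=B_{D_k}$, the annuli $E_m:=B_{2^mD_k}\setminus B_{2^{m-1}D_k}$ for $0<m<n$, and the remaining set $E_n$. On $E_m$, the weight $\omega$ is comparable to $2^{\gamma(n-m)}$. The first estimate follows from \eqref{e.morrey} by summing over $m$.

If a form $f$ is supported in $E_{m'}$, then $P_Zf$ is harmonic in the ball of radius $2^{m'-2}D_k$. By \eqref{e.morrey}, the operator $\mathbf 1_{E_m}P_Z\mathbf 1_{E_{m'}}$ has norm $O(2^{-2\gamma|m-m'|})$ for $m\le m'$. By symmetry, this holds for all $m,m'$. Schur's test gives the second estimate.\qed

\subsection{Proof of Lemma~\ref{lem:count}}\mbox{}

\step1 Number of components.

Let $p$ have level $n$, and write $\en:=\en(p)$. Let $N_k$ be the number of its $\ell_k$-connected components. We claim that
\begin{equation}\label{e.components}
\sum_{k\le n}N_k\log\ell_k\lesssim\en\log\beta .
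\end{equation}
For $k<n$, each $\ell_{k+1}$-connected component of $p$ is a component of $S_k$ that violates \eqref{e.rule}. Let $N'_k$ count those that violate only the condition on the charge. Since the mass of $p$ is $O(\en)$,
\begin{equation}\label{e.recursion}
N_{k+1}\le\tfrac12N_k+C\en\,\ell_k^{-\nu}+N_k' .
\end{equation}

Take a component counted by $N_k'$. It has diameter at most $D_k$. For each integer $r\in[2D_k,\ell_{k+1}/4]$, the field $\nabla(-\Delta)^{-1}u_p$ has non-zero integer flux out of the square of radius $r$ around a fixed plaquette of this component. So the dual edges leaving these squares carry energy at least $c\log\ell_k$. Their inner endpoints lie at distance between $D_k$ and $\ell_{k+1}/4$ from $p$. Hence these sets of edges are disjoint for different $k$, and by separation also for different components. It follows that $\sum_kN_k'\log\ell_k\lesssim\en$.

We multiply \eqref{e.recursion} by $\log\ell_{k+1}=\frac32\log\ell_k$ and sum over $k<n$. The first term on the right is absorbed, because $\frac12\cdot\frac32<1$. Since $N_0\log\ell_0\lesssim\en\log\beta$, we obtain \eqref{e.components}.

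\step2 Proof of \eqref{e.count}.

The cluster is $\ell_{n+1}$-connected. So it has a spanning tree with at most $N_k$ edges of length in $(\ell_k,\ell_{k+1}]$ for each $k\le n$, and all other edges of length at most $\ell_0$. By \eqref{e.components}, the product of the edge lengths is at most $\beta^{C\en}$. Since $N_n\ge1$, we also have $R_p\le\beta^{C\en}$.

There are at most $4^m$ rooted plane trees with $m$ vertices, and $\sum_{x\ne0}|x|^{-3}<\infty$ on $\Z^2$. The sum of $e^{-\text{mass}}$ over the possible data of one plaquette is also finite. Since $m$ and the mass are $O(\en)$, the sum of $\beta^{-C\en(p)}$ over the types with given level and given $x_p$ is at most $1$ for large $C$. Increasing $C$ gains any fixed power of $(\beta R_p)^{-1}$. We may then sum over the $O(R_p^2)$ positions of $x_p$ and over the levels, which gives \eqref{e.count}.

\step3 Almost orthogonality.

For $p\in I$, set $h_p:=\nabla(-\Delta)^{-1}u_p$. Let $H_k$ be the sum of the $h_p$ of level at least $k$, and let $s_k$ be the sum of the $|h_p|^2$ of level $k$. Then $|H_{k_*}|^2=s_{k_*}$, and for $k<k_*$,
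\[
|H_k|^2-|H_{k+1}|^2-s_k=\sum_{p\text{ of level }k}h_p\cdot f_p,\qquad f_p:=H_k+H_{k+1}-h_p .
\]
On $B(x_p,R_p/3)$, the field $f_p$ is the gradient of a harmonic function. The charge $u_p$ has zero sum, its support has diameter at most $D_k$, and $\sum|u_p|\lesssim\ell_k^\nu|h_p|$. The mean value inequality gives
\[
|h_p\cdot f_p|\lesssim\ell_k^\nu\frac{D_k}{\ell_{k+1}}\,|h_p|\,|f_p|_{B(x_p,R_p/3)}\le\ell_k^{-1/3}|h_p|\,|f_p|_{B(x_p,R_p/3)}.
\]
These balls are disjoint, so $|H_k|^2\ge(1-C\ell_k^{-1/3})(|H_{k+1}|^2+s_k)$. Since $\sum_k\ell_k^{-1/3}$ is small, we conclude that $|H_0|^2\ge\frac12\sum_ks_k$.\qed

\end{document}
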